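# Spaces and moduli spaces of positively curved metrics on spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the moduli space of metrics of strictly positive sectional curvature has infinitely many components on every sphere $S^{4k-1}$, $k\ge2$, and on every exotic 7-sphere. We construct homotopy classes of infinite order in the space of positively curved metrics on $S^n$, in a range of degrees growing linearly with $n$. We also give a closed simply connected manifold whose moduli space of positively curved metrics has infinite fundamental group.

## 1. Introduction

For a closed manifold $M$, let $\mathcal R^+(M)\subset\mathcal R^{\rm scal}(M)$ be the spaces of metrics of positive sectional and positive scalar curvature, with the $C^\infty$ topology. Put $\mathcal M^+(M)=\mathcal R^+(M)/\mathrm{Diff}(M)$.

### Previous results

*Components.* Kreck and Stolz [KS] found Aloff–Wallach spaces for which $\mathcal M^+$ is disconnected. Infinitely many components were known under weaker curvature conditions:

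- for positive scalar curvature (Carr [Ca]) and positive Ricci curvature (Wraith [Wr]) on $S^{4k-1}$;
- for $\sec\ge0$ on Milnor spheres (Dessai [De], Goodman [Go1]), on all homotopy 7-spheres [Go2], and on certain manifolds other than spheres in each dimension $4k-1\ge7$ [DKT].

*Higher homotopy.* Botvinnik, Ebert and Randal-Williams [BERW] proved that $\pi_j\mathcal R^{\rm scal}(S^n)$ is infinite if $n\ge6$ and $4\mid n+j+1$. Finding higher homotopy classes for positive sectional curvature was posed as a problem in [HSS]. Classes of order two are constructed in [CSS], and classes of infinite order in [Fr] for manifolds with a nonzero rational Pontryagin class. All these lie in an orbit of the diffeomorphism group. Hertl [He] treats the observer moduli space of $\mathbb CP^n$. Tuschmann and Wiemeler [TW] find higher rational homotopy in moduli spaces of nonnegatively curved metrics, using torus factors.

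*Existence.* He, Liu and Yau [HLY] recently constructed positively curved metrics on all homotopy 7-spheres. Their method has been extended to many other exotic spheres [DHZ, CDZ, GG1, GG2].

### New results

**Theorem A.** For every $k\ge2$, the space $\mathcal M^+(S^{4k-1})$ has infinitely many connected components. The same holds for every homotopy 7-sphere $\Sigma$. In fact, every value of the Kreck–Stolz invariant on $\mathcal R^{\rm scal}(\Sigma)$ is attained on $\mathcal R^+(\Sigma)$.

**Theorem B.** Let $n\ge6$, $j\ge1$ and $n+j+1=4k$. Suppose that $j\le3$, or that $k\ge10$ and $j\le n-8$. Then $\pi_j\mathcal R^+(S^n)$, based at the round metric, contains an element of infinite order. It keeps infinite order in $\mathcal R^{\rm scal}(S^n)$ and in the observer moduli spaces for both curvature conditions.

The observer moduli space is the quotient by the diffeomorphisms that fix a point and act as the identity on its tangent space.

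**Theorem C.** Let $\Sigma^{10}$ be a homotopy 10-sphere of order three. Then $\mathcal M^+(\Sigma^{10})$ contains a loop that is nonzero in rational homology. The same holds for $\mathcal R^+(S^{4k-2})/\mathrm{Diff}^+(S^{4k-2})$ for every $k\ge2$.

All three theorems also hold for $\sec\ge0$ and for $\mathrm{Ric}>0$.

To my knowledge, $\mathcal M^+$ was not known to be disconnected for any sphere. Nor was it known to have infinitely many components, or infinite fundamental group, for any simply connected manifold. Theorems B and C, and Theorem A for $k\ge3$, appear to be new even for $\sec\ge0$. I do not know whether Theorem B holds for all $j$.

### Method

The main geometric step is Theorem 2.1. It joins the round metric to its pullback by certain exotic diffeomorphisms through positively curved metrics, and it does so in families. Its two curvature estimates adapt those of [HLY, §§3, 5]. We apply them on a single convex hypersurface, one dimension lower, and obtain an isotopy instead of a gluing. Section 3 turns paths of positively curved metrics into positively curved metrics one dimension higher. The rest of the paper computes the Kreck–Stolz invariants of the resulting families. No theorem from the 2026 preprints is assumed.

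Throughout, $G=S^3$ is the group of unit quaternions with its metric of curvature one, and $g_0$ is the unit round metric. The conditions defining $\mathcal R^+$ and $\mathcal R^{\rm scal}$ are open, so we may take families to be smooth and paths to be constant near their ends.

## 2. Twisting the round metric

Write points of $S^n\subset\mathbb R^n\times\mathbb R$ as $(v\sin t,-\cos t)$, with $|v|=1$ and $0\le t\le\pi$. Let $S_-$ be the cap $\{t\le\pi/3\}$.

A **twist** consists of a representation $\rho:G\to SO(n)$ and a smooth map $\theta:S^n\to G$ such that
$$\theta(qx)=q\,\theta(x)\,q^{-1}$$
and $\theta=1$ outside a compact subset of the interior of $S_-$. Put $\hat\theta(x)=\theta(x)x$. Since $\theta\circ\hat\theta=\theta$, we have $\widehat{\theta^d}=\hat\theta^{\,d}$ for all $d\in\mathbb Z$. Thus $\hat\theta$ is an equivariant diffeomorphism supported in the disc $S_-$.

**Theorem 2.1.** Let $(\rho_b,\theta_b)$ be a compact smooth family of twists. There is a family of paths $\gamma_b$ in $\mathcal R^+(S^n)$ from $g_0$ to $\hat\theta_b^*g_0$, consisting of $\rho_b$-invariant metrics. If $\theta_b=1$ for all $b$ near a closed set of parameters, then $\gamma_b$ can be taken constant on that set.

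Recall that the *Cheeger deformation* of a $G$-invariant metric $g$ on $M$ is the quotient metric of $(M\times G,\ g+r^2g_G)$ under the diagonal action, with $r$ constant. It converges smoothly to $g$ as $r\to\infty$. It preserves $\sec>0$ by O'Neill's formula, because horizontal planes project injectively to $TM$.

*Proof.* **Step 1: the metrics.** On the principal right $G$-bundle $P=S^n\times G$, consider the free *star action* $q\star(x,p)=(\rho_b(q)x,qp)$. The map $(x,p)\mapsto p^{-1}x$ identifies its quotient with $S^n$, and the principal action descends to $\rho_b$. The map
$$F_b(x,p)=(x,\theta_b(x)^{-1}p)$$
commutes with both actions and descends to $\hat\theta_b$.

Let $\omega_0=p^{-1}dp$. The connections
$$\omega_{b,\sigma}=(1-\sigma)\omega_0+\sigma F_b^*\omega_0,\qquad 0\le\sigma\le1,$$
are star-invariant, and they equal $\omega_0$ outside $S_-$. Given a rotationally symmetric metric $g$ and function $r>0$ on $S^n$, let $g(\omega)$ be the star quotient of $g+r^2|\omega|^2$. Then
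$$g(\omega_{b,1})=\hat\theta_b^*\,g(\omega_0).\tag{1}$$
We will make the curvature of $P$ positive on all star-horizontal planes, for all $b$ and $\sigma$. O'Neill's formula then gives $g(\omega_{b,\sigma})\in\mathcal R^+(S^n)$.

**Step 2: choice of $g$ and $r$.** We choose constants $\lambda$, $\ell_1>1$ and $\varepsilon$, in that order. Let $\ell(t)$ be smooth and nondecreasing, equal to $1$ on $[0,\pi/3]$ and to $\ell_1$ on $[\pi/2,\pi]$. Put
$$z(t)=-1+\int_0^t\ell(\tau)\sin\tau\,d\tau,\qquad D=\cos^2t+\ell^2\sin^2t .$$
Let $g$ be induced by the embedding $(v\sin t,z(t))$ into $\mathbb R^{n+1}$. It is round on $S_-$. The principal curvatures along meridians and parallels are, respectively,
$$\frac{\ell+\ell'\sin t\cos t}{D^{3/2}}>0,\qquad \frac{\ell}{\sqrt D}\ge1 .$$
Let $\mathrm{II}$ be the resulting positive definite second fundamental form. Set $r=\varepsilon(1-\lambda\varepsilon^2z)$. Since $z$ is a height function,
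$$\operatorname{Hess}r=-\lambda\varepsilon^3\frac{\cos t}{\sqrt D}\,\mathrm{II}.\tag{2}$$
We take $\varepsilon\le1/2$ so small that $\varepsilon/2\le r\le2\varepsilon$ and $|dr|\le\varepsilon^2$.

**Step 3: points near which $\omega=\omega_0$.** Here $P$ is a warped product. Let $\xi=X+U$ and $\eta=Y+V$, with $X,Y$ tangent to the base and $U,V$ tangent to the fibre. The unnormalised sectional curvature is
$$\begin{aligned}R(\xi,\eta)={}&R_g(X,Y)+\frac{1-|dr|^2}{r^2}|U\wedge V|^2\\&-\frac1r\Big(\operatorname{Hess}r(X,X)|V|^2-2\operatorname{Hess}r(X,Y)\langle U,V\rangle+\operatorname{Hess}r(Y,Y)|U|^2\Big).\end{aligned}\tag{3}$$

Let $c_0$ bound the operator norms of $d\rho_b(u)$ for $|u|=1$. The action fields are tangent to the parallels, and $\mathrm{II}(X,X)$ is at least the squared length of the component of $X$ along the parallel. So a star-horizontal vector $X+U$ satisfies
$$|U|^2\le c_0^2\,r^{-2}\sin^2t\ \mathrm{II}(X,X).$$
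In particular, a star-horizontal plane has a basis $\xi,\eta$ with $X,Y$ independent and $\mathrm{II}(X,Y)=0$.

For $t\le\pi/2$, (2) and (3) give $R(\xi,\eta)>0$. For $t\ge\pi/2$ we have $\sin^2t/\sqrt D\le1/\ell_1$, and hence
$$R(\xi,\eta)\ge \mathrm{II}(X,X)\,\mathrm{II}(Y,Y)\Big(1-\frac{16c_0^2\lambda}{\ell_1}\Big).$$
This is positive if $\ell_1>16c_0^2\lambda$.

**Step 4: the cap.** Let $\Omega$ be the curvature of $\omega_{b,\sigma}$. On $S_-$, both $|\Omega|$ and $|\nabla\Omega|$ are bounded independently of $b,\sigma,\lambda,\ell_1,\varepsilon$.

Let $e_i$ be the horizontal lifts of an orthonormal frame that is synchronous at the point considered. Let $v_a$ be $r^{-1}$ times the fundamental fields of an orthonormal basis of the Lie algebra, with structure constants $c_{abc}$. Koszul's formula gives
$$\begin{aligned}\nabla_{e_i}e_j&=\nabla^g_{e_i}e_j-\tfrac r2\Omega^a_{ij}v_a,&\nabla_{e_i}v_a&=\tfrac r2\Omega^a_{ij}e_j,\\ \nabla_{v_a}e_i&=\tfrac r2\Omega^a_{ij}e_j+e_i(\log r)v_a,&\nabla_{v_a}v_b&=\tfrac1{2r}c_{abc}v_c-\delta_{ab}\operatorname{grad}\log r .\end{aligned}$$
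Also $v_b(\Omega^a_{ij})=-r^{-1}c_{bca}\Omega^c_{ij}$.

The curvature components are sums of derivatives and products of these coefficients. The terms free of $\Omega$ give (3). The others are of three kinds.

- Horizontal derivatives of $r\Omega$ are $O(\varepsilon)$. They have three horizontal indices and one vertical index.
- Vertical derivatives of $r\Omega$, and products of $r\Omega$ with $c_{abc}/r$, are constant multiples of $\sum_cc_{abc}\Omega^c_{ij}$. This is skew in $i,j$ and in $a,b$. So these terms contribute $O(|X\wedge Y||U\wedge V|)$ to $R(\xi,\eta)$.
- Products of $r\Omega$ with $r\Omega$ or with $dr/r$ are $O(\varepsilon^2)$.

Write $\xi\wedge\eta=\alpha_0+\alpha_1+\alpha_2$ according to the number of vertical factors. On $S_-$, (2) gives $-r^{-1}\operatorname{Hess}r\ge\frac14\lambda\varepsilon^2g$. So there is a constant $C$, independent of all the parameters, with
$$\begin{aligned}R(\xi,\eta)&\ge|\alpha_0|^2+\frac{\lambda\varepsilon^2}4|\alpha_1|^2+\frac{|\alpha_2|^2}{8\varepsilon^2}-C\big(|\alpha_0||\alpha_2|+\varepsilon|\alpha_0||\alpha_1|+\varepsilon^2|\xi\wedge\eta|^2\big)\\&\ge\Big(\frac12-C\varepsilon^2\Big)|\alpha_0|^2+\Big(\frac\lambda4-C^2-C\Big)\varepsilon^2|\alpha_1|^2+\Big(\frac1{8\varepsilon^2}-C^2-C\varepsilon^2\Big)|\alpha_2|^2 .\end{aligned}$$
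Choose $\lambda>4(C^2+C)$, then $\ell_1$ as in Step 3, and then $\varepsilon$ small. All the metrics $g(\omega_{b,\sigma})$ now have $\sec>0$.

**Step 5: the path.** We join $g(\omega_0)$ to $g_0$ in three stages.

1. Decrease $\lambda$ to $0$. Step 3 applies on the whole sphere throughout.
2. Let the now constant $r$ tend to infinity. This undoes a Cheeger deformation of $g$.
3. Deform $\ell$ linearly to $1$, through strictly convex hypersurfaces.

Let $c_b$ be the reverse of this path. Define $\gamma_b$ by following $c_b$, then $g(\omega_{b,\sigma})$, then $\hat\theta_b^*c_b$ backwards. The pieces match by (1). Where $\theta_b=1$, this path runs along $c_b$ and returns, so a cutoff in $b$ shrinks it to the constant path on the given closed set. ∎

## 3. Spindles

For $\varphi\in\mathrm{Diff}^+(S^n)$, the twisted sphere $\Sigma_\varphi$ is $\mathbb R\times S^n$ with two poles added. The charts at the poles are $e^\tau x$ and $e^{-\tau}\varphi(x)$. Let $\gamma$ be a path in $\mathcal R^+(S^n)$ from $g_0$ to $\varphi^*g_0$, extended constantly outside $[0,1]$.

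**Lemma 3.1.** For all small $\delta>0$ there is a function $u(\tau)$ such that
$$e^{2u(\tau)}\big(d\tau^2+\gamma(\delta\tau)\big)$$
extends to a positively curved metric on $\Sigma_\varphi$ that is round near the poles. The same $\delta$ and $u$ work for any compact family of paths.

We call this metric the **spindle** of $\gamma$.

*Proof.* Every plane has a basis $X,\ a\partial_\tau+bY$, where $X,Y$ are orthonormal and tangent to $S^n$, and $a^2+b^2=1$. Let $\kappa>0$ be a lower curvature bound along $\gamma$. By the Gauss, Codazzi and Riccati equations, the curvature of this plane for $d\tau^2+\gamma(\delta\tau)$ is at least
$$(\kappa-O(\delta^2))b^2-O(\delta)|ab|-O(\delta^2)a^2\ \ge\ \tfrac\kappa2b^2-C\delta^2a^2 .$$
Also $\operatorname{Hess}u=u''d\tau^2+O(\delta|u'|)$. After the conformal change, and enlarging $C$,
$$e^{2u}\sec\ \ge\ b^2\big(\tfrac\kappa2-u'^2-C\delta|u'|\big)+a^2\big(-u''-C\delta^2-C\delta|u'|\big).$$
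Fix $N>0$ with $N^2>C+CN$, and put $u=-e^{N\delta\tau}$ on $[0,1/\delta]$. The second bracket is positive. Since $|u'|\le Ne^N\delta$, so is the first when $\delta$ is small.

Outside this interval the cylinder is round, and
$$e^{2u}\sec=b^2(1-u'^2)-a^2u''.$$
Extend $u$ so that $|u'|<1$ and $u''<0$ everywhere, and $u'=-\tanh\tau$ for large $|\tau|$. The metric is then round near both poles. ∎

The spindle of the constant path lies in the component of $g_0$: interpolate $u$ linearly with $-\log\cosh\tau$.

## 4. The Kreck–Stolz invariant of a family

We use the following facts from [KS, §2]. Let $T^{4k-1}$, $k\ge2$, be a closed spin manifold with vanishing rational Pontryagin classes. There is a locally constant function $s(T,\cdot):\mathcal R^{\rm scal}(T)\to\mathbb Q$. It is invariant under spin isometries, additive under disjoint union, and changes sign with the orientation.

Put
$$a_k=\frac1{2^{2k+1}(2^{2k-1}-1)}.$$
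The polynomial $\hat A_k+a_kL_k$ does not involve $p_k$. For a compact spin manifold $Z$ with boundary $T$, lift the rational Pontryagin classes to $H^*(Z,T)$ and define
$$t(Z)=a_k\operatorname{sign}Z-\langle\hat A_k+a_kL_k,[Z,T]\rangle .$$
Then $s(T,g)-t(Z)$ is an integer, the index of a Dirac operator. It vanishes if $g$ extends to a metric of positive scalar curvature on $Z$ that is a product near the boundary.

A bundle over a compact base, with fibrewise metrics of positive scalar curvature, has positive scalar curvature on its total space once the base is scaled up. That metric is well defined up to isotopy, and we use it to define $s$ for families.

**Lemma 4.1.** Let $M^n$ be a homotopy sphere.

(a) Let $j\ge1$ and $n+j+1=4k$. For a closed stably framed $B^j$ and a map $h:B\to\mathcal R^{\rm scal}(M)$, the number $s(h):=s(B\times M,h)$ is a linear function of $h_*[B]\in H_j(\mathcal R^{\rm scal}(M);\mathbb Q)$.

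(b) Let $n=4k-2$ and $\varphi\in\mathrm{Diff}^+(M)$. A path $\gamma$ in $\mathcal R^{\rm scal}(M)$ from $g$ to $\varphi^*g$ gives a family on the mapping torus $T_\varphi$. Its invariant $s(\varphi,\gamma)$ is independent of the spin structure and is additive under composition of such pairs.

*Proof.* (a) For a framed bordism $B'$, the product $B'\times M$ has zero Pontryagin classes and zero signature. So $s$ is a homomorphism on framed bordism, which is rationally homology.

(b) Two pairs and their composite bound a family over a pair of pants. Its total space has cohomology only in degrees $0,1,n,n+1$, so $t=0$. This gives additivity for diffeomorphisms with chosen spin lifts. Changing the lift amounts to composing with a constant family over a framed circle, which has $s=0$ by (a). ∎

**Lemma 4.2.** Let $\gamma_b$ be paths in $\mathcal R^+(S^n)$ from $g_0$ to $\varphi^*g_0$, parametrised by a closed stably framed $B$ with $n+\dim B+2=4k$. Then the family of spindles on $B\times\Sigma_\varphi$ and the family on $B\times T_\varphi$ have the same invariant $s$.

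*Proof.* Perform surgery on the two poles. By Gromov–Lawson and Gajer [GL, Ga], the trace carries a metric of positive scalar curvature that extends the spindle and is a product near the boundary. The construction takes place in the round neighbourhoods of the poles. So it is independent of $b$, and it produces a rotationally symmetric neck.

The resulting metric on $T_\varphi$ is therefore conformal to $d\tau^2+\gamma_b(\delta\tau)$, closed up by a round cylinder. Both metrics have positive scalar curvature. They are isotopic, continuously in $b$, because positivity of scalar curvature is a convex condition on the conformal factor in the Yamabe normalisation.

The trace has cohomology only in degrees $0,1,n+1$, and the top degree is detected on $\Sigma_\varphi$. Its product with $B$ therefore has zero rational Pontryagin classes and zero signature. Thus $t=0$. ∎

**Corollary 4.3.** If $j\ge2$ and $s$ is nonzero on $\pi_j(\mathcal R^+(S^n),g_0)$, then it is nonzero on $\pi_{j-1}(\mathcal R^+(S^{n+1}),g_0)$.

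*Proof.* Regard a based map from $S^j$ as an $S^{j-1}$-family of loops and take spindles. The map $S^{j-1}\times S^1\to S^j$ has degree $\pm1$, so Lemmas 4.1(a) and 4.2 apply. ∎

The next lemma is a relative, fibrewise form of the theorem of Lawson and Yau [LY].

**Lemma 4.4.** Let $Z^{4k}$ be spin and fibre over a closed manifold, with compact connected fibres. Suppose that $G$ acts nontrivially on the fibre and commutes with the structure group. Suppose that $\partial Z$ has vanishing rational Pontryagin classes and carries fibrewise $G$-invariant metrics with $\sec>0$. Then $s(\partial Z)=t(Z)$.

*Proof.* Extend the metrics to fibrewise invariant metrics on $Z$ that are products near the boundary. Apply the fibrewise Cheeger deformation, with $r$ decreasing from $\infty$. The boundary metrics keep $\sec>0$, and the collars remain products. So it suffices to show that every fibre $M$ has positive scalar curvature for small $r$.

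All constants below are uniform by compactness. By O'Neill's formula, sectional curvatures stay above some $-C$. We therefore need only one plane at each point whose curvature tends uniformly to infinity.

Let $K_u$ be the action fields, and let $\sigma_1\ge\sigma_2\ge\sigma_3$ be the singular values of $u\mapsto K_u(x)$. Nontrivial orbits of $G$ have dimension at least two. The slice theorem thus gives $\sigma_2\ge c\operatorname{dist}(x,M^G)$, or $\sigma_2\ge c$ if $M^G$ is empty.

Suppose first that $\sigma_2\ge r^{5/4}$. Write $K_{u_a}=\sigma_aX_a$ with orthonormal singular vectors. The horizontal vectors $(X_a,-\sigma_au_a/r^2)$, $a=1,2$, span a plane of curvature at least
$$\frac1{r^2}\prod_{a=1}^2\frac{\sigma_a^2}{r^2+\sigma_a^2}-C\ \ge\ \frac1{4r}-C .$$

Otherwise $x$ is within $O(r^{5/4})$ of $M^G$, so all $K_u(x)$ with $|u|=1$ are $O(r^{5/4})$. The isotropy representations at fixed points are nontrivial, so there are unit vectors $u,X,Y$ with $X\perp Y$ and $\langle\nabla_XK_u,Y\rangle\ge c$. The horizontal lifts $\xi,\eta$ with $M$-components $X,Y$ have $G$-components of length $O(r^{1/4})$. The vertical Killing field $\tilde K_u$ on $M\times G$ has length at most $2r$, and O'Neill's tensor satisfies
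$$|\langle A_\xi\eta,\tilde K_u\rangle|=|\langle\nabla_\xi\tilde K_u,\eta\rangle|\ge c-O(r^{1/2}).$$
So the quotient curvature of this plane is at least $c'r^{-2}-C$. ∎

## 5. Dimension seven

We recall a construction from [Sp]; see also [GG1, §§2–3]. Let $V$ be a representation of $G$. Let $P\to S(V\oplus\mathbb R)$ be a principal $G$-bundle with a commuting free action $\star$ covering the linear action.

On the fibres over the two poles, $\star$ is given by an automorphism of $G$, which is inner. Radial parallel transport for an invariant connection therefore trivialises $P$ over both hemispheres, with $\star$ as in §2. The transition function $\theta:S(V)\to G$ is conjugation equivariant. So, up to orientation, $P/\star$ with the residual principal action is equivariantly diffeomorphic to $\Sigma_{\hat\theta}$.

Suppose that $V$ has a fixed unit vector, and take it as the north pole of $S(V)$. There $\theta=\pm1$. Multiplying $\theta$ by this sign changes $\hat\theta$ by an equivariant rotation. Next, precompose $\theta$ with an equivariant collapse onto the north pole of the complement of a small southern cap. This changes $\hat\theta$ by an equivariant isotopy. Hence **in this case $\theta$ can be taken to be a twist**.

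Now take $P=Sp(2)\to S^7$, the projection to the first column, with
$$q\star Q=\operatorname{diag}(q,q)\,Q\operatorname{diag}(\bar q,1).$$
Here $V=\operatorname{Im}\mathbb H\oplus\operatorname{Im}\mathbb H\oplus\mathbb R$. We obtain a twist $\theta$ on $S^6$ for which $\Sigma_{\hat\theta}$ is the Gromoll–Meyer sphere. Let $\gamma$ be the path given by Theorem 2.1. Its spindle is $G$-invariant.

The star action is the diagonal part of the free $G\times G$-action $Q\mapsto\operatorname{diag}(q_1,q_1)\,Q\operatorname{diag}(\bar q_2,1)$. Hence $\Sigma_{\hat\theta}$ bounds the disc bundle
$$Z=(Sp(2)\times D^4)/(G\times G)\longrightarrow S^4 .$$
The principal action commutes with $G\times G$, so it extends to $Z$. By [GM], this is Milnor's bundle of type $(2,-1)$. With a suitable orientation, $\operatorname{sign}Z=1$ and $p_1^2[Z]=36$. Lemmas 4.2 and 4.4 give
$$\pm s(\hat\theta,\gamma)=t(Z)=\frac{4\operatorname{sign}Z-p_1^2[Z]}{896}=-\frac1{28}.$$

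By Lemmas 4.1(b) and 4.2, the spindles of the powers of $(\hat\theta,\gamma)$ are positively curved homotopy 7-spheres realising every value $s\in\frac1{28}\mathbb Z$. Modulo $\mathbb Z$, the number $-s$ is the Eells–Kuiper invariant. This invariant takes values in $\frac1{28}\mathbb Z/\mathbb Z$ and classifies oriented homotopy 7-spheres [EK]. So on each such sphere the entire coset of $\mathbb Z$ available to $s$ is realised by positively curved metrics.

Finally, $\pi_0\mathrm{Diff}^+(S^6)\cong\mathbb Z/28$ by Cerf's theorem [Ce], so $\hat\theta^{28}$ is isotopic to the identity. Pulling back $g_0$ along an isotopy closes the 28th power of $\gamma$ to a loop. We have proved:

**Proposition 5.1.** On every homotopy 7-sphere, $s$ takes the same values on $\mathcal R^+$ as on $\mathcal R^{\rm scal}$, and these form a coset of $\mathbb Z$. There is a loop in $\mathcal R^+(S^6)$, based at $g_0$, with $s=1$.

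## 6. Families in higher dimensions

For an odd power series $f(x)=x+\cdots$, put $w=f(x)^2$ and
$$N_f(m,i)=[e^{2i}w^{m+1}]\ \frac e{f(e)}\cdot\frac{f(2x)}{2x}\cdot\left(\frac{f(x-e)f(x+e)}{f(x)^2}\right)^{1/2}.\tag{4}$$
Brackets denote a coefficient. We expand first in $e$, and the coefficients are Laurent series in $w$. Write $N_{\hat A}$ for $f=2\sinh(x/2)$ and $N_L$ for $f=\tanh x$. With $k=m+i+1$, set
$$N(m,i)=N_{\hat A}(m,i)+a_kN_L(m,i).$$

**Proposition 6.1.** Let $m\ge2$ and $0\le i\le m-1$, and suppose that $N(m,i)\ne0$. Then $s$ is nonzero on $\pi_{4i+1}(\mathcal R^+(S^{4m+2}),g_0)$. If $i=0$, it is also nonzero on $\pi_3(\mathcal R^+(S^{4m}),g_0)$.

The proof uses family versions of the semifree actions and projective fillings of [DHZ, CDZ, GG2]. The number $N(m,0)$ is the one appearing in Galaz-García's formula for the Eells–Kuiper invariant [GG2].

### 6.1 The parameter space

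We treat both assertions together. We will use an integer $a\in\{1,3\}$ and a closed connected stably framed manifold $Y^{4i}$. Over $Y$ we need an oriented real bundle $\Lambda$ of rank $3-a$, a quaternionic bundle $E$ of rank $m$, and an isometric trivialisation
$$\Lambda\oplus E\cong Y\times\mathbb R^n,\qquad n=4m+3-a.$$

For $a=3$, take $Y$ to be a point, and put $i=0$ and $e=0$.

For $a=1$, start with the tautological bundles over the simply connected space
$$\mathcal F=SO(4m+2)/(SO(2)\times Sp(m)),$$
and let $e$ be the Euler class of $\Lambda$. This space fibres over the complex quadric $SO(4m+2)/(SO(2)\times SO(4m))$, on which $e$ is a nonzero multiple of the Kähler class. The fibre $SO(4m)/Sp(m)$ is rationally $(4m-2)$-connected. Hence $e^{2i}\ne0$ in $H^*(\mathcal F;\mathbb Q)$. Since framed bordism is rationally homology, there is a map $Y\to\mathcal F$ with $\langle e^{2i},[Y]\rangle\ne0$. Pull the bundles back to $Y$.

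### 6.2 The family of metrics

Let $G$ act by scalars on $E$ and trivially on $\Lambda$. The free part of $S(\Lambda\oplus E\oplus\mathbb R)$ is the fibre product of $S(E)$ with the open disc bundle of $\Lambda\oplus\mathbb R$. Let $X=\mathbb HP(E)$ be the projective bundle, and let $I=[0,1]$.

Over $X$ we have the bundle of 3-discs $I^{a-1}\times D(\Lambda\oplus\mathbb R)$. Consider gauge transformations of the Hopf bundle $S(E)\to X$, pulled back to this disc bundle, that are the identity on its boundary. They are sections of a bundle of groups with fibre $S^3$. Each has a degree $d$ on a single 3-disc.

There is one with $d\ne0$. It suffices to construct it over $\mathcal F$, or over the point, where $X$ is simply connected. Up to homotopy, the disc bundle is then built from its boundary with one 3-cell, no 4-cells and finitely many higher cells. Start with degree one on the 3-cell. The remaining obstructions have values in the finite groups $\pi_q(S^3)$, $q\ge4$. Replacing a section by its $N$th power multiplies the next obstruction by $N$, so the obstructions can be killed in turn.

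After smoothing and shrinking the support, we obtain a family of twists $\theta_b$ on $S^n$. It is parametrised by $b\in Y\times I^{a-1}$ and is trivial near $Y\times\partial I^{a-1}$.

Kupers and Randal-Williams [KRW, Theorem A] prove that
$$\pi_q(B\mathrm{Diff}_\partial(D^n))\otimes\mathbb Q=0\qquad\text{for even }n\ge6\text{ and }q<n-1 .$$
We have $4i+a<n-1$. So the same power argument lets us assume that $b\mapsto\hat\theta_b$ is nullhomotopic in $\mathrm{Diff}_\partial(D^n)$, relative to $Y\times\partial I^{a-1}$.

Follow the path $\gamma_b$ of Theorem 2.1 by the pullbacks of $g_0$ along this nullhomotopy. This gives a map
$$h:B=Y\times S^a\longrightarrow\mathcal R^+(S^n)$$
that factors through the suspension $\Sigma^a(Y_+)$. The rational Hurewicz map of this suspension is surjective. Proposition 6.1 therefore follows from Lemma 4.1(a) and the formula
$$s(h)=\pm\,d\,\langle e^{2i},[Y]\rangle\,N(m,i),\tag{5}$$
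which we now prove.

The nullhomotopy identifies $(B\times S^n,h)$ with the bundle $T_\theta\to B$ clutched by $\hat\theta$. On $T_\theta$ the metrics are fibrewise $G$-invariant.

### 6.3 An equivariant bordism

Let $\Delta=S^a\times S(\Lambda\oplus\mathbb R^2)$, a bundle over $Y$ with four-dimensional fibres. Let $D_1,D_2\subset S(\Lambda\oplus\mathbb R^2)$ be disjoint polar caps, each a copy of $D(\Lambda\oplus\mathbb R)$.

Over $\Delta$, take the bundle with fibres $\mathbb HP(E\oplus\mathbb H)=E\cup\mathbb HP(E)$. Cut it over $I^{a-1}\times\{\frac12\}\times D_1$, where $S^a=I^a/\partial I^a$. Reglue by $v\mapsto\theta(v/|v|)v$, and call the result $K$.

Then $K$ is a closed topological $4k$-manifold with a fibrewise $G$-action. It has a section $\sigma:\Delta\to K$, given by $0\in E$. It is smooth except along the part of $\sigma$ lying over $D_1$. The complement of $\sigma$ is a quaternionic line bundle $\xi$ over $\hat X=\Delta\times_YX$.

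From each fibre of $K\to B$, remove the interiors of $D_1\times D(E)$ and $D_2\times D(E)$, and round the corners. This leaves a smooth bundle $Z\to B$ of connected $G$-manifolds. Its boundary consists of $T_\theta$ and an untwisted copy of $B\times S^n$. We give the latter the round metrics, so it has $s=0$.

Stably, the tangent bundle of $K\setminus\sigma$ is
$$\Lambda+\mathrm{Hom}_{\mathbb H}(\mathcal H,E)-\mathrm{End}_{\mathbb H}(\mathcal H)+\xi,\tag{6}$$
where $\mathcal H$ is the Hopf line bundle. Every summand is spin, and $\sigma$ has codimension $4m$. So $Z$ is spin. We can adjust its spin structure by $H^1(B;\mathbb Z/2)$ to induce the required one on $T_\theta$. Lemma 4.4 gives $s(h)=\pm t(Z)$.

From now on cohomology is rational. By Novikov's theorem, $K$ has rational Pontryagin classes. Each removed disc bundle is homotopy equivalent to a section in its boundary. So it has zero Pontryagin classes, and it has no cohomology in degree $2k>\dim B$. Thus $Z$ and $K$ have the same signature and the same decomposable Pontryagin numbers.

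Let $u$ generate $H^a(S^a)$. By Leray–Hirsch, $H^*(K)$ is free over $H^*(S^a)$. So $uH^*(K)$ is its own orthogonal complement, and $\operatorname{sign}K=0$. Consequently
$$s(h)=\pm\langle\hat A_k+a_kL_k,[K]\rangle.\tag{7}$$

### 6.4 The characteristic numbers

Let $U\in H^4(\Delta)$ be $u$ times the Thom class of $D_1$, so that $U^2=0$. Let $y\in H^4(K)$ be the Thom class of $\xi$, with the sign for which $y|_{\hat X}=-c_2(\xi)$. Clutching changes $c_2$ by $\pm dU$. After choosing the sign of $U$, the class
$$z=y-dU$$
restricts to $-c_2(\mathcal H)$ on $\hat X$.

Write formally $z=x^2$ and $c(E)=\prod_{\alpha=1}^m(1-x_\alpha^2)$. Since $\Lambda\oplus E$ is trivial,
$$(1+e^2)\prod_\alpha(1+x_\alpha^2)^2=1.\tag{8}$$
By (6), the total Pontryagin class $p(K)$ agrees on $K\setminus\sigma$ with
$$p^\natural=(1+e^2)\,\frac{(1+y)^2}{1+4z}\prod_\alpha\big(1+(x-x_\alpha)^2\big)\big(1+(x+x_\alpha)^2\big).$$

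**We may replace $p(K)$ by $p^\natural$ in (7).** By the Thom isomorphism, $p(K)-p^\natural=\sigma_!(c)$ for some $c\in H^*(\Delta)$. Over a point of $S^a$ away from the cut, $K$ is a smooth projective bundle, and there $p(K)=p^\natural$. The Gysin map of a section is injective, so $c$ vanishes on this slice. Hence $c$ is a multiple of $u$.

On the other hand, $\sigma^*y=0$ and (8) show that $\sigma^*p^\natural-1$ is a multiple of $U$, hence of $u$. Since $u^2=0$, the components of $\sigma_!(c)$ annihilate each other and all positive-degree components of $p^\natural$. As $\hat A_k+a_kL_k$ is decomposable, the replacement is justified.

Put $\Pi(z)=\prod_\alpha(z-x_\alpha^2)$. Integration along $X\to Y$ sends $\psi(z)$ to $\pm\operatorname{Res}_{z=0}\psi\,dz/\Pi$. We claim that, for any power series $\Phi(y,z)$ over $H^*(Y)$,
$$\int_K\Phi=\pm\,d\int_Y\operatorname*{Res}_{z=0}\ \partial_y\Big(\frac\Phi y\Big)\Big|_{y=z}\frac{dz}{\Pi(z)},\tag{9}$$
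with a sign independent of $\Phi$.

It suffices to check monomials $y^lz^r$ with coefficients in $H^*(Y)$. We have $\int_Ky\Psi=\pm\int_{\hat X}\Psi$, and only terms linear in $U$ contribute on $\hat X$.

- For $l\ge1$, the linear term of $(z+dU)^{l-1}z^r$ is $(l-1)\,dU\,z^{l+r-2}$, as required.
- For $l=0$ and $r\ge2$, write $z^r=y\,(y^{r-1}-r\,dU\,y^{r-2})$. The linear term of the bracket is $-dU\,z^{r-2}$, as required.
- For $l=0$ and $r\le1$, both sides vanish.

The multiplicative class with characteristic series $x/f(x)$, evaluated on $p^\natural$, is
$$\Phi=\frac e{f(e)}\cdot\frac{f(2x)}{2x}\cdot\frac{y}{f(\sqrt y)^2}\cdot\frac{\Pi(z)}{\prod_\alpha f(x-x_\alpha)f(x+x_\alpha)} .$$
By (8), $2\sum_\alpha x_\alpha^{2r}=-e^{2r}$ for all $r\ge1$. Taking logarithms gives
$$\prod_\alpha\frac{f(x)^2}{f(x-x_\alpha)f(x+x_\alpha)}=\left(\frac{f(x-e)f(x+e)}{f(x)^2}\right)^{1/2}.$$
So the differential in (9) is the series in (4) multiplied by $w^{-m}d(w^{-1})$. Residues are invariant under the change of variable from $z$ to $w$. Hence
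$$\int_K\Phi=\pm\,d\,\langle e^{2i},[Y]\rangle\,N_f(m,i),$$
with a sign independent of $f$. Together with (7), this proves (5) and Proposition 6.1. ∎

## 7. Nonvanishing

Let $\nu$ be the 2-adic valuation, and let $\mathcal O=\mathbb Z_{(2)}$.

**Proposition 7.1.** We have $N(m,i)\ne0$ in each of the following cases:

(a) $i=0$ and $m\ge2$;

(b) $1\le i\le m$ and $\nu((2i)!)>m$.

Part (a) also follows from the 2-adic computations in [GG2].

*Proof.* Define
$$\frac{\sinh x}x=\sum_rA_r\big(4\sinh^2\tfrac x2\big)^r,\qquad\frac{\tanh2x}{2x}=\sum_rB_r(\tanh^2x)^r .$$
The classical expansion
$$\Big(\sum_rA_rw^r\Big)^{-1}=\sum_r\frac{(-w)^r}{(2r+1)\binom{2r}r}\tag{10}$$
gives $A_2=-1/180$ and $A_3=1/1512$.

**(a)** Here $N(m,0)=A_k+a_kB_k$ with $k\ge3$. We have
$$\sum_r B_rw^r=(1+w)^{-1}\Big(\sum_r\frac{w^r}{2r+1}\Big)^{-1}.$$
The sequence $1/(2r+1)$ is log-convex. By Kaluza's theorem [Ka], the second factor is therefore $1-\sum_{r\ge1} c_rw^r$ with $c_r\ge0$. It is positive on $(0,1)$, so $\sum c_r\le1$. Thus $|B_k|\le2$.

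Next, $A_k$ is the residue at $0$ of $\sinh^2x\big/\big(x(2\cosh x-2)^{k+1}\big)$. Moving the contour to $\operatorname{Im}x=\pm\pi$ gives, for $k\ge2$,
$$|A_k|=\int_{\mathbb R}\frac{\sinh^2v}{(v^2+\pi^2)(2\cosh v+2)^{k+1}}\,dv .$$
By Cauchy–Schwarz this sequence is log-convex. Hence
$$|A_{k+1}/A_k|\ge|A_3/A_2|=\tfrac5{42}>\tfrac1{16}>a_{k+1}/a_k .$$
Since $|A_3|>1/1984=2a_3$, we get $|A_k|>2a_k\ge a_k|B_k|$ for all $k\ge3$.

**(b)** We show that the two summands of $N(m,i)$ have different valuations. We use
$$\nu\binom{1/2}r=-\nu((2r)!),\qquad \nu((2r)!)\le2r-1\quad(r\ge1).$$
The number $\nu\binom{2r}r$ is the binary digit sum of $r$, which is less than $r$ for $r\ge2$. So after substituting $w=2w'$, the series (10) lies in $\mathcal O[[w']]$ and is congruent to $1+w'$ modulo 2. Therefore
$$\nu(A_r)=-r .$$

*The $\hat A$ term.* For $f=2\sinh(x/2)$ we have $f(x-e)f(x+e)=w-f(e)^2$. Thus
$$N_{\hat A}=\sum_{r=0}^i(-1)^r\binom{1/2}rA_{m+1+r}\,[e^{2i-1}]f(e)^{2r-1}.$$
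For $r=0$, the last factor is $(2^{1-2i}-1)\beta_{2i}/(2i)!$, where $\beta_{2i}$ is the Bernoulli number. By von Staudt's theorem $\nu(\beta_{2i})=-1$. So the term $r=0$ has valuation
$$\nu_0=-2i-\nu((2i)!)-m-1 .$$
For $r\ge1$, all derivatives of $\sinh^{2r-1}$ at $0$ are integers divisible by $(2r-1)!$. Hence
$$\nu\big([e^{2i-1}]f(e)^{2r-1}\big)\ge2r-2i+\nu((2r-1)!)-\nu((2i-1)!).$$
The $r$th term thus has valuation at least $\nu_0+(r-\nu(2r))+\nu(2i)$, which exceeds $\nu_0$. So $\nu(N_{\hat A})=\nu_0$.

*The $L$ term.* We claim that $\nu(N_L)\ge2$. The series $\operatorname{artanh}$ has coefficients in $\mathcal O$, and hence so does $\tanh$. Put
$$w=\tanh^2x,\qquad \tau=\tanh^2e,\qquad q=\sinh^2x=\frac w{1-w}.$$
Then
$$\frac{\tanh2x}{2x}=\frac{\sum_rA_r(4q)^r}{1+2q}\in\mathcal O[[2q]],\qquad \frac{f(x-e)f(x+e)}{f(x)^2}=1-\frac{\tau(1-w)^2(1+2q)}{w(1-w\tau)} .$$
Expand the square root in (4) binomially. The term $r=0$ is an $\mathcal O$-multiple of $B_{m+1}$. This lies in $4\mathcal O$, because $\tanh(2x)/2x\in1+4\mathcal O[[x^2]]$ and $x^2\in w\,\mathcal O[[w]]$.

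The terms with $r\ge1$ are $\mathcal O$-linear combinations of the numbers
$$\binom{1/2}r\,[w^{m+1}]\ w^{r'-r}(1-w)^{2r}(2q)^l,\qquad r',l\ge0,\quad r+r'\le i .$$
If $l\le2r$, the series is a Laurent polynomial of degree $r+r'\le m$, so the coefficient vanishes. If $l>2r$, the valuation is at least $2r+1-\nu((2r)!)\ge2$. This proves the claim.

It follows that $\nu(a_kN_L)\ge-2m-2i-1$. This exceeds $\nu_0$ when $\nu((2i)!)>m$. ∎

## 8. Proofs of the main theorems

### Proof of Theorem B

We first show that $s$ is nonzero on $\pi_j(\mathcal R^+(S^n),g_0)$.

- For $k=2$, the only case is $(n,j)=(6,1)$, which is Proposition 5.1.
- For $k\ge3$ and $j\le3$, Propositions 6.1 and 7.1(a) give the case $(n,j)=(4k-4,3)$. Corollary 4.3 gives the other two.
- For $k\ge10$, take $m=\lceil k/2\rceil$ and $i=k-1-m$. Then $i\ge4$ and $i+1\le m\le i+2$, so $\nu((2i)!)=i+\nu(i!)\ge i+3>m$. Propositions 6.1 and 7.1(b) give the case $n=4m+2\le2k+4$. The condition $j\le n-8$ means $n\ge2k+4$, so Corollary 4.3 gives the rest.

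The homomorphism $s$ is defined on $\pi_j\mathcal R^{\rm scal}(S^n)$, so the classes have infinite order there as well. Moreover, $s$ vanishes on families $\varphi_b^*g_0$, since these are isomorphic to constant families. The projection to the observer moduli space is a principal bundle by Ebin's slice theorem [Eb]. Its homotopy sequence shows that the classes keep infinite order in the quotient. ∎

### Proof of Theorem A

By the preceding proof, there is a based loop in $\mathcal R^+(S^{4k-2})$ with $s\ne0$. By Lemmas 4.1 and 4.2, the spindles of its iterates are positively curved metrics on $S^{4k-1}$ with unbounded $|s|$. For homotopy 7-spheres, use Proposition 5.1.

On a homotopy sphere, $|s|$ is locally constant and invariant under all diffeomorphisms. It therefore descends to a locally constant function on $\mathcal M^+$, and this function takes infinitely many values. ∎

### Proof of Theorem C

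We first show that loops with $s\ne0$ survive in the oriented moduli space.

Let $M^{4k-2}$ be a homotopy sphere. Let $\mathcal R_0$ be a component of $\mathcal R^{\rm scal}(M)$, with universal cover $\tilde{\mathcal R}_0$. Let $\Gamma$ be the topological group of pairs consisting of some $\varphi\in\mathrm{Diff}^+(M)$ preserving $\mathcal R_0$ and a lift of $\varphi^*$ to $\tilde{\mathcal R}_0$.

Join a point of $\tilde{\mathcal R}_0$ to its image and apply Lemma 4.1(b). This defines a locally constant homomorphism $s:\Gamma\to\mathbb Q$, independent of the point. Its kernel $\Gamma_0$ is open. It contains every point stabiliser, since these are isometry groups and so have finitely many components.

The action of $\mathrm{Diff}(M)$ on metrics is proper [Eb]. So if $x_l\to x$ and $x_l\psi_l\to x$ in $\tilde{\mathcal R}_0$, with $\psi_l\in\Gamma$, then a subsequence of the $\psi_l$ converges to an element fixing $x$. That subsequence eventually lies in $\Gamma_0$. Thus each point has a neighbourhood disjoint from its translates by $\Gamma\setminus\Gamma_0$.

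It follows that
$$\tilde{\mathcal R}_0/\Gamma_0\longrightarrow\tilde{\mathcal R}_0/\Gamma$$
is a regular covering of a component of $\mathcal R^{\rm scal}(M)/\mathrm{Diff}^+(M)$, with deck group $s(\Gamma)\subset\mathbb Q$. The monodromy along the image of a loop $h$ in $\mathcal R_0$ is $s(h)$. If $s(h)\neq0$, that image is therefore nonzero in rational homology. Together with the proof of Theorem B, this settles $S^{4k-2}$.

Sperança [Sp, Theorem 1] realises a homotopy 10-sphere of order three as a quotient $P/\star$ as in §5. The representation is $V=\mathbb R^3\oplus\mathbb H\oplus\operatorname{Im}\mathbb H$, with $G$ acting trivially on $\mathbb R^3$. The two spheres of order three differ only in orientation. By §5 and Theorem 2.1, we have $\Sigma^{10}=\Sigma_\varphi$ for some $\varphi$ admitting a path $\gamma$ in $\mathcal R^+(S^9)$ from $g_0$ to $\varphi^*g_0$.

The case $(n,j)=(9,2)$ of Theorem B gives a circle of based loops $h_b$ in $\mathcal R^+(S^9)$ with $s(h)\ne0$. The spindles of the concatenations $h_b*\gamma$ form a loop in $\mathcal R^+(\Sigma^{10})$. By Lemma 4.2, its invariant is that of the corresponding family on $S^1\times T_\varphi$.

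Take the product of $S^1$ with the $S^9$-bundle over a pair of pants that expresses this concatenation. It has zero rational Pontryagin classes and zero signature. So the invariant of our loop is $\pm s(h)$ plus the invariant of the constant family $\gamma$. The latter is zero by Lemmas 4.2 and 4.1(a). Our loop therefore has $s\ne0$.

Finally, a homotopy sphere of order three has no orientation-reversing diffeomorphism. Thus $\mathrm{Diff}(\Sigma^{10})=\mathrm{Diff}^+(\Sigma^{10})$, and the first part of the proof applies. ∎

### Other curvature conditions

All our classes are detected in positive scalar curvature, so the results hold for $\mathrm{Ric}>0$.

A metric with $\sec\ge0$ on a homotopy sphere is not flat, so its conformal Laplacian has positive first eigenvalue. Conformal change by the normalised first eigenfunction gives a continuous, diffeomorphism-equivariant map into $\mathcal R^{\rm scal}$. On $\mathcal R^+$ this map is equivariantly homotopic to the inclusion. Hence the results also hold for $\sec\ge0$.

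## References

- [BERW] B. Botvinnik, J. Ebert, O. Randal-Williams, *Infinite loop spaces and positive scalar curvature*, Invent. Math. 209 (2017).
- [Ca] R. Carr, *Construction of manifolds of positive scalar curvature*, Trans. Amer. Math. Soc. 307 (1988).
- [Ce] J. Cerf, *La stratification naturelle des espaces de fonctions différentiables réelles et le théorème de la pseudo-isotopie*, Publ. Math. IHÉS 39 (1970).
- [CDZ] Z. Chen, S. Deng, H. Zhang, *Positive sectional curvature on a family of exotic fifteen-spheres*, arXiv:2610.03310.
- [CSS] D. Crowley, T. Schick, W. Steimle, *The Gromoll filtration, Toda brackets and positive scalar curvature*, J. Topol. 11 (2018).
- [De] A. Dessai, *On the moduli space of nonnegatively curved metrics on Milnor spheres*, arXiv:1712.08821.
- [DHZ] S. Deng, Z. Hu, H. Zhang, *Positive sectional curvature and non-isometric circle actions on a family of eleven-spheres*, arXiv:2609.32680.
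- [DKT] A. Dessai, S. Klaus, W. Tuschmann, *Nonconnected moduli spaces of nonnegative sectional curvature metrics on simply connected manifolds*, arXiv:1601.04877.
- [Eb] D. Ebin, *The manifold of Riemannian metrics*, Proc. Sympos. Pure Math. 15 (1970).
- [EK] J. Eells, N. Kuiper, *An invariant for certain smooth manifolds*, Ann. Mat. Pura Appl. 60 (1962).
- [Fr] G. Frenck, *Diffeomorphisms and positive curvature*, arXiv:2104.10595.
- [Ga] P. Gajer, *Riemannian metrics of positive scalar curvature on compact manifolds with boundary*, Ann. Global Anal. Geom. 5 (1987).
- [GG1] F. Galaz-García, *Positive sectional curvature on the exotic 8-sphere and order-three homotopy 10-spheres*, arXiv:2609.38126.
- [GG2] F. Galaz-García, *Positive sectional curvature on exotic spheres in infinitely many dimensions*, arXiv:2610.31528.
- [GL] M. Gromov, H. B. Lawson, *The classification of simply connected manifolds of positive scalar curvature*, Ann. of Math. 111 (1980).
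- [GM] D. Gromoll, W. Meyer, *An exotic sphere with nonnegative sectional curvature*, Ann. of Math. 100 (1974).
- [Go1] M. J. Goodman, *On the moduli spaces of metrics with nonnegative sectional curvature*, arXiv:1712.01107.
- [Go2] M. J. Goodman, *Moduli spaces of nonnegatively curved metrics on exotic spheres*, arXiv:2107.02310.
- [He] T. Hertl, *Moduli spaces of positive curvature metrics in dimension four and beyond*, arXiv:2310.14115.
- [HLY] Y.-H. He, Z. Liu, S.-T. Yau, *Positive sectional curvature on all smooth 7-spheres*, arXiv:2609.29426.
- [HSS] B. Hanke, T. Schick, W. Steimle, *The space of metrics of positive scalar curvature*, arXiv:1212.0068.
- [Ka] T. Kaluza, *Über die Koeffizienten reziproker Potenzreihen*, Math. Z. 28 (1928).
- [KRW] A. Kupers, O. Randal-Williams, *On diffeomorphisms of even-dimensional discs*, arXiv:2007.13884.
- [KS] M. Kreck, S. Stolz, *Nonconnected moduli spaces of positive sectional curvature metrics*, J. Amer. Math. Soc. 6 (1993).
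- [LY] H. B. Lawson, S.-T. Yau, *Scalar curvature, non-abelian group actions, and the degree of symmetry of exotic spheres*, Comment. Math. Helv. 49 (1974).
- [Sp] L. D. Sperança, *Pulling back the Gromoll–Meyer construction and models of exotic spheres*, Proc. Amer. Math. Soc. 144 (2016).
- [TW] W. Tuschmann, M. Wiemeler, *On the topology of moduli spaces of non-negatively curved Riemannian metrics*, arXiv:1712.07052.
- [Wr] D. Wraith, *On the moduli space of positive Ricci curvature metrics on homotopy spheres*, Geom. Topol. 15 (2011).
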